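# Unentangled proofs cannot count: an oracle separating SBP from QMA(2)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a QMA(2) verifier that distinguishes sets $S\subseteq[N]$ of size at least $2w$ from sets of size at most $w$ needs either proofs of $m=\Omega(w^{1/3})$ qubits or $\sqrt{N/w}\,/\,\mathrm{poly}(m)$ membership queries. This gives a classical oracle relative to which $\mathsf{SBP}\cap\mathsf{coSBP}$, and hence $\mathsf{AM}\cap\mathsf{coAM}$, is not contained in $\mathsf{QMA}(2)$. In particular, no relativizing argument converts PCPs into short unentangled proofs. We also show, without oracles, that short unentangled proofs cannot certify binary phase states. Our method deletes elements of $S$ one at a time and repairs the product witness after each deletion.

## 1. Introduction

In $\mathsf{ApxCount}_{N,w}$ we have query access to $x\in\{0,1\}^N$. We must accept if $|x|\ge 2w$ and reject if $|x|\le w$. This problem captures the class $\mathsf{SBP}$, which lies between $\mathsf{MA}$ and $\mathsf{AM}$ relative to every oracle [BGM06].

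An **$(m,T)$-verifier** receives two unentangled $m$-qubit proofs and makes $T$ quantum queries to $x$, where $m,T\ge1$. Its other operations are unrestricted. Let $\mathrm{val}(x)$ be its maximum acceptance probability over product proofs. It solves a problem if $\mathrm{val}\ge 2/3$ on yes-instances and $\mathrm{val}\le1/3$ on no-instances. Allowing more unentangled provers changes the total proof length and the query count by only constant factors [HM13].

### Previous results

**One proof.** Kretschmer [Kre19] proved $mT=\Omega(\min\{\sqrt w,\sqrt{N/w}\})$ for QMA verifiers and deduced an oracle with $\mathsf{SBP}\not\subseteq\mathsf{QMA}$. Aaronson, Kothari, Kretschmer and Thaler [AKKT20] obtained the essentially optimal bound: $m=\Omega(w)$ or $T=\Omega(\sqrt{N/w})$. Nirkhe [Nir26] gave another proof. All three arguments amplify the verifier without lengthening the witness [MW05] and then guess the witness. No such amplification is available for QMA(2).

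**Two proofs.** Fixing the proofs and applying the hybrid argument [BBBV97] gives an oracle with $\mathsf{coNP}\not\subseteq\mathsf{QMA}(2)$. That argument ignores the proof length. It therefore says nothing about approximate counting, which takes $O(1)$ queries given a long proof. Replacing the two proofs by classical descriptions and applying [AKKT20] gives only $m=\Omega(\log w)$ or $T=\Omega(\sqrt{N/w})$. To my knowledge, no superlogarithmic bound on $m$ was known, nor any oracle placing $\mathsf{SBP}$, $\mathsf{AM}$ or even $\mathsf{MIP}$ outside $\mathsf{QMA}(2)$.

Bostanci et al. [BGH+26] recently separated QMA(2) from QMA with a quantum oracle, and a classical-oracle version has been announced (see the references of [DM26]). Those separations are lower bounds against QMA. Whether approximate counting is in QMA(2) is raised as an open question in [BGH+26].

### New results

Divide the input into $n$ blocks of $B$ bits. For $s\in[B]^n$ and $J\subseteq[n]$, let $x_{s,J}$ be the string whose ones are at the positions $(j,s_j)$ with $j\in J$. The main theorem says that $m$-qubit unentangled proofs can certify only $O(m^3)$ randomly placed ones.

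**Theorem 1.** There is an absolute constant $C$ with the following property. Let $B\ge n^{20}T^2$ and $1\le k\le n$, and fix an $(m,T)$-verifier. With probability at least $1-4^{-k}$ over uniform $s\in[B]^n$, there is a set $J\subseteq[n]$ of size $k$ such that
$$\mathrm{val}(x_{s,J})\ \ge\ \mathrm{val}(x_{s,[n]})-C\sqrt{m^3/k}.$$

**Theorem 2.** Every $(m,T)$-verifier for $\mathsf{ApxCount}_{N,w}$ satisfies
$$m=\Omega(w^{1/3})\qquad\text{or}\qquad T=\Omega\big(\sqrt{N/w}\,/\,m^{30}\big).$$

With no proof at all, $O(\sqrt{N/w})$ queries suffice [BHT98]. So for superpolylogarithmic $w$, unentangled proofs of polylogarithmic length save at most a polylogarithmic factor. The exponent $1/3$ cannot be raised above $1/2$ (Proposition 8).

**Theorem 3.** There is a classical oracle $A$ with $\mathsf{SBP}^A\cap\mathsf{coSBP}^A\not\subseteq\mathsf{QMA}(2)^A$. Hence neither $\mathsf{AM}^A\cap\mathsf{coAM}^A$ nor $\mathsf{MIP}^A$ is contained in $\mathsf{QMA}(2)^A$. The separating language also has a $\mathsf{QMA}^+$ protocol relative to $A$ with completeness $3/4$ and soundness $1/2+o(1)$.

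Here $\mathsf{QMA}^+$ is QMA with proofs promised to have nonnegative amplitudes.

Theorem 3 bears on whether $\mathsf{QMA}(2)=\mathsf{NEXP}$. Existing approaches take the non-relativizing PCP characterization of NEXP as given and try to simulate the PCP verifier with short unentangled proofs [JW23, AAGW26]. Theorem 3 shows that this second step cannot relativize either. Nor can any simulation of nonnegative-amplitude proofs in QMA(2), which is the route proposed in [JW23].

There is also a barrier that involves no oracle. For $\sigma\in\{\pm1\}^D$, with $D$ a power of two, let $|\sigma\rangle=D^{-1/2}\sum_y\sigma_y|y\rangle$. A **phase-state certifier** takes two unentangled $m$-qubit proofs and either rejects or outputs a state on $\mathbb C^D$. Its subnormalized output $\rho$ must satisfy two conditions:

- For every $\sigma$, some proofs give $\langle\sigma|\rho|\sigma\rangle\ge2/3$.
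- For all proofs, $\|\rho-p\tau\|_1\le1/3$ for some $p\in[0,1]$ and some mixture $\tau$ of states $|\sigma\rangle$.

**Theorem 4.** Every phase-state certifier has $m=\Omega(D^{1/63})$.

State-testing lower bounds, such as that of [AAGW26] for low-degree phase states, concern testers that receive copies of the state. Theorem 4 allows arbitrary encodings and arbitrary auxiliary proofs.

### Proof idea

Suppose $a$ ones remain. We show that one of them can be deleted at a cost of $O((m/a)^{3/2})$ in value. These costs are summable.

After symmetrization, an optimal witness has the form $\psi\otimes\psi$. Take $2t\approx a/m$ copies of $\psi$. They occupy at most $a$ qubits, which is too few to locate most of the ones (Section 2). So for some block $j$ there is a vector $\Psi$, with constant overlap with $\psi^{\otimes 2t}$, on which a chosen family of procedures cannot notice the deletion of block $j$.

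The vector $\Psi$ is entangled, and $t$ is far too small for a general de Finetti theorem to apply. The main step (Section 3) uses the optimality of $\psi$ to turn $\Psi$ back into a product witness. The loss is $O(t^{-3/2})$, independent of the dimension.

Section 2 is in the spirit of direct product theorems for search [KŠW07]. Section 3 uses three familiar devices:

- contraction of a symmetric vector against a product state, as in de Finetti arguments such as [JWX26];
- the use of copies of a state to drive an evolution [LMR14];
- the averaging in von Neumann's mean ergodic theorem.

All implicit constants below are absolute.

## 2. A short state locates few ones

Call a block *empty* if all its bits are zero.

**Lemma 5.** Let $X\subseteq J\subseteq[n]$. Let $g$ be a real polynomial of degree at most $d$, with $|g|\le1$ on Boolean inputs, that vanishes whenever some block in $X$ is empty. Then
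$$|\mathbb E_s\, g(x_{s,J})|\le(2d^2/B)^{|X|}.$$

*Proof.* Take $j\in X$ and fix arbitrary Boolean values in the other blocks. Let $\pi(p)$ be the expectation of $g$ when the bits of block $j$ are independent Bernoulli$(p)$ variables. Then $\deg\pi\le d$ and $|\pi|\le1$ on $[0,1]$, so the Markov brothers' inequality gives $|\pi'(0)|\le2d^2$. Since $g$ vanishes when block $j$ is empty, $\pi'(0)$ is the sum of $g$ over the $B$ ways to place a single one in block $j$.

Averaging over $s_j$ therefore gives a polynomial in the other blocks that is bounded by $2d^2/B$ on all Boolean inputs. It has degree at most $d$ and vanishes whenever a block in $X\setminus\{j\}$ is empty. Rescale and repeat. ∎

**Lemma 6.** Let $J\subseteq[n]$ have size $a\ge1$, and put $b=\lceil\log_2(16n)\rceil$. Let $R_j(x)$, for $j\in J$, be matrices on a space of dimension at most $2^a$ whose entries are polynomials of degree at most $q$. Suppose that $0\preceq R_j(x)\preceq I$ on Boolean inputs, and that $R_j(x)=0$ whenever block $j$ is empty. If $B\ge2(abq)^2(32n)^4$, then
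$$\Pr_s\Big[\ \Big\|\sum_{j\in J}R_j(x_{s,J})\Big\|>a/2\ \Big]\le(4n)^{-a}.$$

*Proof.* Put $\ell=ab$ and $\delta=2(\ell q)^2/B$, so that $\delta\le(32n)^{-4}\le2^{-4b}$. Expand $\operatorname{tr}(\sum_jR_j)^\ell$.

If the set of entries of a sequence $(j_1,\dots,j_\ell)$ is $X$, then Lemma 5 applies to $2^{-a}\operatorname{Re}\operatorname{tr}(R_{j_1}\cdots R_{j_\ell})$ and bounds its expectation by $\delta^{|X|}$. There are at most $|X|^\ell$ such sequences. Since $\sum_jR_j\succeq0$, the probability in question is at most
$$(2/a)^\ell\ \mathbb E\operatorname{tr}\Big(\sum_jR_j\Big)^\ell\le2^a\sum_{X\subseteq J}(2|X|/a)^\ell\,\delta^{|X|}.$$
The inequality $y\le2^y$ at $y=4|X|/a$ gives $(2|X|/a)^\ell\le2^{-\ell}2^{4b|X|}$. So each summand is at most $2^{-\ell}$, and the total is at most $4^a2^{-ab}\le(4n)^{-a}$. ∎

## 3. Repairing a product witness

Let $H$ be a finite-dimensional complex Hilbert space. A **symmetric test** is an operator $M$ on $H\otimes H$ with $0\preceq M\preceq I$ and $M\cdot\mathrm{SWAP}=M$. Put
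$$h(M)=\max_{\|\psi\|=1}\langle\psi\otimes\psi,\ M(\psi\otimes\psi)\rangle .$$
Given symmetric tests $M,M'$ and an integer $t\ge3$, define
$$\Delta=M-M',\qquad U=\frac{\sqrt t\,I-2iM}{\sqrt{t+4}},\qquad K_r=\Delta_{1,2}\,U_{1,r+2}\cdots U_{1,4}U_{1,3}\quad(0\le r<t).\tag{1}$$
The operator $K_r$ acts on $H^{\otimes2t}$, subscripts name registers, and $K_0=\Delta_{1,2}$. All these operators have norm at most 1.

**Lemma 7 (repair lemma).** Let $\psi$ be a unit vector attaining $h(M)$. Suppose some $\Psi$ in the symmetric subspace $\mathrm{Sym}^{2t}(H)$ satisfies
$$\langle\psi^{\otimes2t},\Psi\rangle=1,\qquad\|\Psi\|\le2,\qquad\|K_r\Psi\|\le t^{-2}\quad(0\le r<t).$$
Then $h(M')\ge h(M)-O(t^{-3/2})$.

*Proof.* We may assume that $t$ exceeds any fixed constant. Put $\lambda=h(M)\in[0,1]$. For $a,b\in H$ define
$$a*b=(I\otimes\langle\psi|)\,M(a\otimes b),\qquad G_a b=b*a.$$
The product $*$ is bilinear and symmetric, and $a*b$ is the image of $a\otimes b$ under a fixed contraction. The operator $G_\psi$ is Hermitian.

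At $\psi$, the derivative of the objective in a direction $b\perp\psi$ is $4\operatorname{Re}\langle b,\psi*\psi\rangle$. By optimality this vanishes for all such $b$, so
$$\psi*\psi=\lambda\psi.\tag{2}$$

**Step 1: a linear functional.** Let $v$ be a variable ranging over $\psi^\perp$, and put $\varphi=\psi+v$. Polynomials in $v$ will involve no complex conjugates.

Let $f$ be a vector-valued polynomial in $v$ of degree at most $2t$. Homogenizing with $\langle\psi,\varphi\rangle=1$, we can write $f(v)=\Lambda(\varphi^{\otimes2t})$ for a unique linear map $\Lambda$ on $\mathrm{Sym}^{2t}(H)$. Define
$$\mathcal E[f]=\Lambda(\Psi).$$
Then $\mathcal E$ is linear, commutes with fixed linear maps, and satisfies $\mathcal E[1]=1$. We assume no positivity of $\mathcal E$. Every polynomial to which we apply it has degree at most $t+3\le2t$.

We claim that for $1\le j\le3$ and $0\le r\le t$,
$$\big\|\mathcal E[v^{\otimes j}\otimes\varphi^{\otimes r}]\big\|\le2\binom{2t-r}{j}^{-1/2}=O(t^{-j/2}).\tag{3}$$
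With $P=I-|\psi\rangle\langle\psi|$, the vector on the left is
$$\big(P^{\otimes j}\otimes I^{\otimes r}\otimes\langle\psi|^{\otimes(2t-j-r)}\big)\Psi.$$
Fix the $r$ registers that carry the identity. For each choice of $j$ of the other $2t-r$ registers, consider the projector that applies $P$ to those $j$ and $|\psi\rangle\langle\psi|$ to the remaining $2t-r-j$. These projectors are mutually orthogonal. By symmetry, their images of $\Psi$ all have the same norm. This proves (3).

**Step 2: a filter.** Define the $v$-dependent operators
$$Y=\lambda I-2G_\varphi,\qquad Z=\frac{\sqrt t\,I-2iG_\varphi}{\sqrt t-i\lambda}.$$
Then $Y=\gamma(Z-I)$, where $\gamma=-i(\sqrt t-i\lambda)$ and $\sqrt t\le|\gamma|\le\sqrt{t+1}$.

Put $\kappa=\sqrt{t+4}/(\sqrt t-i\lambda)$. Since $\langle\psi,\varphi\rangle=1$, we have $Zb=\kappa(I\otimes\langle\psi|)U(b\otimes\varphi)$. Iterating gives
$$Z^rb=\kappa^r\,(I\otimes\langle\psi|^{\otimes r})\,U_{1,r+1}\cdots U_{1,2}\,(b\otimes\varphi^{\otimes r}).\tag{4}$$
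For $r\le t$ we have $|\kappa|^r\le(1+4/t)^{t/2}\le e^2$. So $Z^rb$ is the image of $b\otimes\varphi^{\otimes r}$ under a fixed linear map of norm at most $e^2$.

For a univariate polynomial $p$ of degree at most $t$, let $|p|$ be the sum of the absolute values of its coefficients. By (3) and (4), for $j\in\{0,1\}$,
$$\begin{aligned}
\big\|\mathcal E[(p(Z)v)\otimes v^{\otimes j}]\big\|&=O\big(|p|\,t^{-(1+j)/2}\big),\\
\big\|\mathcal E[(p(Z)(v*v))\otimes v^{\otimes j}]\big\|&=O\big(|p|\,t^{-(2+j)/2}\big).
\end{aligned}\tag{5}$$
Now define two polynomials in $Z$:
$$F=\frac1t\sum_{r=0}^{t-1}Z^r,\qquad W=-\frac1{\gamma t}\sum_{r=0}^{t-1}\sum_{r'=0}^{r-1}Z^{r'}.$$
Telescoping gives $WY=YW=I-F$ and $YF=\gamma(Z^t-I)/t$. As polynomials in $Z$, they satisfy
$$|F|=1,\qquad|W|\le\sqrt t,\qquad|YW|\le2,\qquad|YF|=O(t^{-1/2}).\tag{6}$$

**Step 3: the new witness.** By (2), $\varphi*\varphi=\lambda\psi+2\,v*\psi+v*v$. Also $Yv=\lambda v-2\,v*\psi-2\,v*v$. Hence
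$$(\lambda I-G_\varphi)\varphi=Yv+v*v.$$
Define $\xi=\varphi-W(\lambda I-G_\varphi)\varphi$. We need two expressions for $\xi$. The last display and $WY=I-F$ give
$$\xi=\psi+u,\qquad u=Fv-W(v*v).\tag{7}$$
The identity $\lambda I-G_\varphi=(\lambda I+Y)/2$ gives
$$\xi=p_0(Z)\varphi,\qquad p_0(Z)=\tfrac12(I+F-\lambda W),\qquad\deg p_0<t,\qquad|p_0|=O(\sqrt t).\tag{8}$$

Put $\bar u=\mathcal E[u]$ and $y=\psi+\bar u$. These are ordinary vectors in $H$, and $y/\|y\|$ will be the new witness. Equations (5)–(7) give
$$\|\bar u\|=O(t^{-1/2}),\qquad\|\mathcal E[u\otimes v]\|=O(t^{-1}),\qquad\|\mathcal E[Yu]\|=O(t^{-1}).\tag{9}$$
Let $Y_0=\lambda I-2G_\psi$, which does not depend on $v$. Since $Y_0u=Yu+2\,u*v$, it follows from (9) that
$$\|Y_0\bar u\|=O(t^{-1}).\tag{10}$$

**Step 4: $y$ is nearly optimal for $M$.** For $a\in H$ let
$$f(a)=\langle a\otimes a,(\lambda I-M)(a\otimes a)\rangle.$$
By the definition of $\lambda$, we have $f\ge0$ everywhere and $f(\psi)=0$.

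Put $\omega=\psi\otimes\bar u+\bar u\otimes\psi$, so that
$$(\psi+\zeta\bar u)^{\otimes2}=\psi^{\otimes2}+\zeta\omega+\zeta^2\bar u^{\otimes2}.$$
Averaging over the cube roots of unity $\zeta$ cancels all cross terms in $f$. Since $f\ge0$,
$$\tfrac13f(y)\le\tfrac13\sum_{\zeta^3=1}f(\psi+\zeta\bar u)=\langle\omega,(\lambda I-M)\omega\rangle+f(\bar u).$$
We have $\|\omega\|^2=2\|\bar u\|^2+2|\langle\psi,\bar u\rangle|^2$ and $\langle\omega,M\omega\rangle=4\langle\bar u,G_\psi\bar u\rangle$. Therefore
$$\langle\omega,(\lambda I-M)\omega\rangle=2\langle\bar u,Y_0\bar u\rangle+2\lambda|\langle\psi,\bar u\rangle|^2\le4\|\bar u\|\,\|Y_0\bar u\|.$$
The last step uses $Y_0\psi=-\lambda\psi$, which gives $\lambda|\langle\psi,\bar u\rangle|\le\|Y_0\bar u\|$. Also $f(\bar u)\le\|\bar u\|^4$. By (9) and (10),
$$f(y)=O(t^{-3/2}).\tag{11}$$

**Step 5: $y$ barely distinguishes $M$ from $M'$.** Define
$$\Phi=\mathcal E[\xi\otimes\varphi+\varphi\otimes\xi-\varphi\otimes\varphi].$$
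Expanding with (7) gives
$$\Phi=\psi^{\otimes2}+\omega+\mathcal E[u\otimes v+v\otimes u-v\otimes v].$$
By (3) and (9), the vector $\eta=y^{\otimes2}-\Phi$ has norm $O(t^{-1})$.

For $0\le r<t$ we have
$$\Delta\,\mathcal E[(Z^r\varphi)\otimes\varphi]=\kappa^r\,\big(I\otimes I\otimes\langle\psi|^{\otimes(2t-2)}\big)K_r\Psi.$$
Indeed, by (4), the linear map applied to $\Psi$ on the right sends $\varphi^{\otimes2t}$ to $\Delta((Z^r\varphi)\otimes\varphi)$. By hypothesis, the right side has norm $O(t^{-2})$. Using (8) and $\Delta\cdot\mathrm{SWAP}=\Delta$, we get
$$\|\Delta\Phi\|=O(\sqrt t\cdot t^{-2})=O(t^{-3/2}).$$
Since $\Delta$ is Hermitian and $\|y\|=O(1)$,
$$\big|\langle y^{\otimes2},\Delta y^{\otimes2}\rangle\big|=\big|\langle y^{\otimes2},\Delta\Phi\rangle+\langle\Delta\Phi,\eta\rangle+\langle\eta,\Delta\eta\rangle\big|=O(t^{-3/2}).\tag{12}$$

Together, (11) and (12) give
$$\langle y^{\otimes2},M'y^{\otimes2}\rangle\ge\lambda\|y\|^4-O(t^{-3/2}).$$
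For large $t$ we have $\|y\|\ge1/2$. Dividing by $\|y\|^4$ completes the proof. ∎

## 4. Proof of Theorem 1

If $k<16m$, the theorem is trivial with $C\ge4$. So assume $n\ge k\ge16m$.

**Symmetrization.** Let $V(x)$ be the verifier's acceptance operator on the two proofs. It satisfies $0\preceq V(x)\preceq I$, and its entries are polynomials in $x$ of degree at most $2T$ [BBC+01]. Let $H=\mathbb C^{2^m}\oplus\mathbb C^{2^m}$, and define the isometry
$$\iota(\alpha\otimes\beta)=\frac{(\alpha,0)\otimes(0,\beta)+(0,\beta)\otimes(\alpha,0)}{\sqrt2}.$$
Then $M(x)=\iota V(x)\iota^\dagger$ is a symmetric test with entries of degree at most $2T$. For $\psi=(\alpha,\beta)$ we have $\iota^\dagger\psi^{\otimes2}=\sqrt2\,\alpha\otimes\beta$. The maximum of $2\|\alpha\|^2\|\beta\|^2$ over unit vectors $\psi$ is $1/2$, so
$$h(M(x))=\mathrm{val}(x)/2.$$

**The operators $R_j$.** Fix $J\subseteq[n]$ of size $a>k$. Put $t=\lfloor a/(2m+2)\rfloor$ and $d=t^5$. Then
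$$4\le t\le n/4,\qquad t\ge a/(8m),\qquad\dim\mathrm{Sym}^{2t}(H)\le2^a.$$
Let $x^{-j}$ be $x$ with block $j$ emptied. Let $K_{j,r}(x)$ be the operator $K_r$ of (1) for the pair $M=M(x)$, $M'=M(x^{-j})$. Let $A_j(x)$ be the compression to $\mathrm{Sym}^{2t}(H)$ of
$$\frac1t\sum_{r=0}^{t-1}K_{j,r}(x)^\dagger K_{j,r}(x),$$
and put
$$R_j(x)=I-(I-A_j(x))^d.$$

On Boolean inputs, both $A_j$ and $R_j$ lie between $0$ and $I$. Both vanish when block $j$ is empty, because then $\Delta=0$. The entries of $K_{j,r}$ have degree at most $2Tt$, so those of $R_j$ have degree at most
$$q=4Tt^6\le Tn^6/2^{10}.$$
With $b=\lceil\log_2(16n)\rceil$ and $n\ge16$,
$$2(abq)^2(32n)^4\le2b^2n^{18}T^2\le n^{20}T^2\le B.$$
So Lemma 6 applies. We have $\sum_{a>k}\binom na(4n)^{-a}\le4^{-k}$. By a union bound, with probability at least $1-4^{-k}$ over $s$,
$$\Big\|\sum_{j\in J}R_j(x_{s,J})\Big\|\le|J|/2\qquad\text{for every $J$ with }|J|>k.\tag{13}$$
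Here each $J$ uses the value of $t$ determined by its size. Fix such an $s$.

**One deletion.** Let $|J|=a>k$ and $x=x_{s,J}$, and let $\psi$ attain $h(M(x))$. By (13), some $j\in J$ has
$$\langle\psi^{\otimes2t},R_j(x)\psi^{\otimes2t}\rangle\le1/2.$$
Write $A=A_j(x)$ and define
$$\Psi=\frac{(I-A)^d\,\psi^{\otimes2t}}{\langle\psi^{\otimes2t},(I-A)^d\,\psi^{\otimes2t}\rangle}.$$
The denominator is at least $1/2$. Thus $\Psi$ is symmetric, $\langle\psi^{\otimes2t},\Psi\rangle=1$, and $\|\Psi\|\le2$. For every $r<t$,
$$\|K_{j,r}(x)\Psi\|^2\le t\,\langle\Psi,A\Psi\rangle\le4t\max_{0\le z\le1}z(1-z)^{2d}\le\frac{4t}{2ed}\le t^{-4}.$$
Lemma 7 now gives
$$\mathrm{val}(x_{s,J\setminus\{j\}})\ge\mathrm{val}(x_{s,J})-O\big((m/a)^{3/2}\big).$$

**Iteration.** Start from $J=[n]$ and delete until $|J|=k$. The deleted blocks may depend on $s$, because (13) holds for all $J$ simultaneously. The total loss is
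$$\sum_{a>k}O\big((m/a)^{3/2}\big)=O\big(\sqrt{m^3/k}\big).\qquad∎$$

## 5. Consequences

### Proof of Theorem 2

Put $k=\lceil16C^2m^3\rceil$. If $k>w$, then $m=\Omega(w^{1/3})$. Otherwise put
$$n=4k,\qquad B=n^{20}T^2,\qquad r=\lfloor w/k\rfloor\ge w/(2k).$$

Suppose $nBr\le N$. Map an $nB$-bit string to an $N$-bit string by repeating each bit $r$ times and padding with zeros. Every $x_{s,[n]}$ maps to a string of weight $4kr\ge2w$. Every $x_{s,J}$ with $|J|=k$ maps to a string of weight $kr\le w$. The composed verifier therefore has value at least $2/3$ on the former and at most $1/3$ on the latter. This contradicts Theorem 1, in which the loss is at most $1/4$.

Hence $N<nBr\le4w\,n^{20}T^2$. Since $n=O(m^3)$, this gives $T=\Omega(\sqrt{N/w}/m^{30})$. ∎

### The readout test

Let $B$ be a power of two, and identify $[B]$ with $\{0,1\}^{\log_2B}$. Given a state on $\mathbb C^n\otimes\mathbb C^B$, the *readout test* applies Hadamard gates to the second register, measures both registers, and queries the resulting position. It accepts if that bit is one. It has two properties.

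**(a)** On input $x_{s,[n]}$, it accepts with certainty the binary phase state
$$|\sigma_s\rangle=(nB)^{-1/2}\sum_{j,z}(-1)^{z\cdot s_j}|j,z\rangle.$$

**(b)** On input $x_{s,J}$, it accepts any state with probability at most the weight of that state on $j\in J$.

### Proof of Theorem 4

Let $n$ be the largest power of two with $n^{21}\le D$, and put $B=D/n\ge n^{20}$. We may assume $n\ge8$. Running the certifier and then the readout test gives an $(m,1)$-verifier.

By (a), its value on every $x_{s,[n]}$ is at least $2/3$. Every binary phase state has weight exactly $|J|/n$ on $j\in J$. So by (b), its value on $x_{s,J}$ with $|J|=n/8$ is at most $1/8+1/3<1/2$. Theorem 1 forces $m=\Omega(n^{1/3})=\Omega(D^{1/63})$. ∎

### Proof of Theorem 3

For each $\nu\ge2$, put $n=2^\nu$ and $B=n^{22}$. The oracle's $\nu$-th slice encodes two $nB$-bit strings $(x^0,x^1)$. We maintain the promise that one has the form $x_{s,[n]}$ and the other has the form $x_{s',J}$ with $|J|\le\sqrt n$. Let $\mathcal L$ contain $1^\nu$ exactly when $x^1$ has weight $n$.

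Querying a random position of $x^1$ accepts with probability $1/B$ if $1^\nu\in\mathcal L$, and with probability at most $1/(2B)$ otherwise. Querying $x^0$ does the same for the complement. So $\mathcal L\in\mathsf{SBP}^A\cap\mathsf{coSBP}^A$.

**Defeating one verifier.** Fix a polynomial-time verifier, a large $\nu$, and all other slices. Then $m,T\le\mathrm{poly}(\nu)\le n$, so $B\ge n^{20}T^2$. Suppose the verifier is correct on every valid $\nu$-th slice. Then $\mathrm{val}(0,x_{s,[n]})\ge2/3$ for all $s$. Theorem 1 with $k=\lfloor\sqrt n\rfloor$ gives $s$ and $J$ with $|J|=k$ and
$$\mathrm{val}(0,x_{s,J})\ge2/3-o(1).$$

Fix proofs attaining this value, and replace $x^0=0$ by $x_{s',[n]}$ for uniform $s'$. Each position of $x^0$ changes with probability $1/B$. By the hybrid argument [BBBV97], the acceptance probability changes by $O(T/\sqrt B)=o(1)$ in expectation. So some valid no-instance has value $2/3-o(1)>1/3$, a contradiction.

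**Diagonalization.** Enumerate the polynomial-time verifiers. For each, choose a large $\nu$ whose slice is not yet fixed. Fix, in any valid way, the other unfixed slices that it can query on $1^\nu$. Then choose a valid $\nu$-th slice on which it errs. Fill any remaining slices validly. The resulting oracle has $\mathcal L\notin\mathsf{QMA}(2)^A$. The containments $\mathsf{SBP}\subseteq\mathsf{AM}\subseteq\mathsf{MIP}$ relativize.

**The $\mathsf{QMA}^+$ protocol.** We adapt the rigidity test of [BFM24]. Write a proof in $\mathbb C^n\otimes\mathbb C^B\otimes\mathbb C^2$ as $\alpha\otimes|+\rangle+\beta\otimes|-\rangle$. Nonnegativity of its amplitudes means $|\beta_{j,z}|\le\alpha_{j,z}$. The verifier measures the last qubit in the $\pm$ basis.

- On outcome $-$, it runs the readout test on $x^1$.
- On outcome $+$, it projects onto the uniform superposition. If this succeeds, it accepts with probability $1/2$.

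On a yes-instance, the proof $(nB)^{-1/2}\sum_{j,z}|j,z,z\cdot s_j\rangle$ is accepted with probability $1/2+1/4$.

On a no-instance, $x^1=x_{s,J}$ with $|J|\le\sqrt n$. Let $\mu$ be the weight of the proof on $j\in J$. By (b) and nonnegativity, the first branch contributes at most $\mu/2$. The second contributes at most $\frac12\big(\sqrt{|J|/n}+\sqrt{1-\mu}\big)^2$. The sum is at most $1/2+o(1)$. ∎

## 6. An upper bound, and what remains open

The QMA bound $m=\Omega(w)$ fails for QMA(2). The following protocol uses the birthday-paradox idea of [ABD+09].

**Proposition 8.** $\mathsf{ApxCount}_{N,w}$ has an $(m,T)$-verifier with $m=O(\sqrt w\log N)$ and $T=O(\sqrt w)$.

*Proof.* For bounded $w$, the prover lists $2w$ elements. Otherwise, $k=\lceil\sqrt w\rceil$ provers each send a state in $\mathbb C^N$. The verifier projects onto the symmetric subspace, rejecting on failure, and measures. It accepts if the $k$ outcomes are distinct elements of $S=\{i:x_i=1\}$.

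The accepted vector is a symmetric multilinear function of the $k$ proofs. Banach's theorem [Ban38] says that a symmetric multilinear form on a finite-dimensional Hilbert space attains its norm on equal arguments. Applying it to each linear functional of the accepted vector, we may assume that all proofs equal one state $\psi$.

The acceptance probability is then $k!$ times the $k$-th elementary symmetric polynomial in $(|\psi_i|^2)_{i\in S}$. This is zero if $|S|<k$. Otherwise, by Maclaurin's inequality, its maximum is $\prod_{i<k}(1-i/|S|)$. This quantity increases with $|S|$. As $w\to\infty$, it tends to $e^{-1/2}$ at $|S|=w$ and to $e^{-1/4}$ at $|S|=2w$.

Amplify this constant gap with a constant number of independent repetitions, and reduce to two provers by [HM13]. ∎

Thus, when $N$ is a sufficiently large polynomial in $w$, the least proof length that allows $O(\sqrt w)$ queries lies between $\Omega(w^{1/3})$ and $O(\sqrt w\log N)$. I have not closed this gap, and I have not optimized the exponents 20, 30 and 63. The argument relies on the deleted ones being hard to find, so it does not settle whether $\mathsf{SZK}\not\subseteq\mathsf{QMA}(2)$ relative to some oracle.
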